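\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\JJ}{\mathcal{J}}

\title[Incidences with fewnomials and Chebyshev systems]{Szemer\'edi--Trotter Theorems for Fewnomials and Chebyshev Systems, with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

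\begin{document}

\begin{abstract}
We prove that $m$ points and the graphs of $n$ functions of the form $c_1x^{\alpha_1}+\dots+c_tx^{\alpha_t}$ have $O_{t,\eps}\big((m+n)^{\eps}(m^{2/3}n^{2/3}+m^{1/3}n+m)\big)$ incidences. The exponents $\alpha_i$ are arbitrary real numbers and may change from one function to the next. For $m\ge n$ this is the Szemer\'edi--Trotter bound, and it is optimal up to the $\eps$. In particular, $n$ points and $n$ sparse polynomials of unrestricted degree have $O_{t,\eps}(n^{4/3+\eps})$ incidences, whereas the Pach--Sharir exponent tends to $3/2$ as $t$ grows. The same bound holds uniformly in all extended complete Chebyshev spaces of dimension $t$. As an application, we extend the Sharir--Zahl incidence theorem, with better exponents, to graphs from any finite-dimensional space of functions definable in an o-minimal structure. This settles a problem of MacArthur and Sheffer for such graphs. The proof uses neither polynomial partitioning nor any assumption on the spacing of the points.
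\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a finite set $\PP$ of points and a finite set $\Gamma$ of curves in the plane, let $I(\PP,\Gamma)$ be the number of pairs $(p,\gamma)\in\PP\times\Gamma$ with $p\in\gamma$. Throughout, $m=|\PP|$ and $n=|\Gamma|$. For lines, Szemer\'edi and Trotter \cite{ST} proved the optimal bound $O(m^{2/3}n^{2/3}+m+n)$. Pach and Sharir \cite{PS} treated curves that meet pairwise in boundedly many points, and of which boundedly many pass through any $d$ points. They obtained
\begin{equation}\label{eqn:pach-sharir}
I(\PP,\Gamma)=O\Big(m^{\frac{d}{2d-1}}n^{\frac{2d-2}{2d-1}}+m+n\Big).
\end{equation}
When $m=n$, the exponent here is $\frac32-\frac1{4d-2}$, against $\frac43$ for lines.

Improvements of \eqref{eqn:pach-sharir} have come from the study of \emph{lenses}, that is, pairs of arcs with the same two endpoints. This line of work began with curves that cross at most twice \cite{TT,ANPPSS,MT}. Its most recent step is due to Chan and Zheng \cite{CZ}, who reach the exponent $61/45$ for $n$ points and $n$ circles. For algebraic curves in general, one has the following.

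\begin{theorem}[Incidences with algebraic curves \cite{SZ}]\label{thm:SZ}
Let $\Gamma$ belong to a $d$-dimensional algebraic family of plane curves of bounded degree, and suppose that no two curves of $\Gamma$ share a component. Then, for every $\eps>0$,
\[
I(\PP,\Gamma)=O\Big(m^{\frac{2d}{5d-4}}n^{\frac{5d-6}{5d-4}+\eps}+m^{2/3}n^{2/3}+m+n\Big).
\]
\end{theorem}

For Pfaffian curves, and for curves definable in o-minimal structures, the general bounds \cite{BR,CGS,Bal} do not go beyond \eqref{eqn:pach-sharir}. MacArthur and Sheffer \cite[Section 2]{MS} pose the problem of extending Theorem \ref{thm:SZ} to these curves. A basic test case is given by \emph{fewnomials} \cite{Kho}, which have a bounded number of terms but no bound on the degree.

\begin{remark}[Why the algebraic proof does not transfer]
Theorem \ref{thm:SZ} is proved by polynomial partitioning, and relies on the fact that a polynomial of degree $D$ has $O(D)$ isolated zeros on each curve. On the curve $y=x^{\alpha}$ with $\alpha$ irrational, the monomials of degree at most $D$ are linearly independent, so such a polynomial can have about $D^2/2$ isolated zeros. The same happens for every integer $\alpha>D$.
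\end{remark}

\subsection{Results: Incidence Theorems}

A \emph{$t$-nomial} is a function $x\mapsto\sum_{i=1}^tc_ix^{\alpha_i}$ on $(0,\infty)$, with $c_i,\alpha_i\in\R$.

\begin{theorem}[Szemer\'edi--Trotter for fewnomials]\label{thm:fewnomials}
For every $t\ge1$ and $\eps>0$ there is a constant $C=C(t,\eps)$ such that, if $\Gamma$ consists of the graphs of $n$ distinct $t$-nomials, then
\begin{equation}\label{eqn:main}
I(\PP,\Gamma)\le C(m+n)^{\eps}\big(m^{2/3}n^{2/3}+m^{1/3}n+m\big).
\end{equation}
\end{theorem}

By treating $x>0$ and $x<0$ separately, one gets the same bound for graphs over $\R$ of polynomials with at most $t$ terms. Our second theorem concerns Chebyshev spaces (Definition \ref{defn:chebyshev}). Their members need not be analytic or definable.

\begin{theorem}[Szemer\'edi--Trotter for Chebyshev spaces]\label{thm:chebyshev}
The bound \eqref{eqn:main} also holds if $\Gamma$ consists of the graphs of $n$ distinct members of a Chebyshev space of dimension $t$. The constant depends only on $t$ and $\eps$, and not on the space.
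\end{theorem}

If $m\ge n$, the term $m^{1/3}n$ can be dropped, and \eqref{eqn:main} agrees with the bound for lines up to the $\eps$.

\subsection{Results: Applications}

In Section \ref{sec:applications} we deduce that graphs from a $d$-dimensional vector space of functions definable in any o-minimal structure satisfy
\[
I(\PP,\Gamma)=O\Big((m+n)^{\eps}\big(m^{\frac{d}{3d-3}}n^{\frac{3d-4}{3d-3}}+m^{2/3}n^{2/3}+m+n\big)\Big).
\]
Up to the $\eps$, this is at least as strong as the bound of Theorem \ref{thm:SZ} for all $m$ and $n$, and it is optimal for $d=3$. It covers, for example, graphs of Pfaffian functions of bounded degree over a fixed Pfaffian chain. We also bound the number of $t$-nomials that pass through many points of a given set.

We do not solve the problem of \cite{MS} for all definable families. Section \ref{sec:discussion} describes what remains open.

\subsection{Method}

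Both theorems follow from a bound on lenses, Theorem \ref{thm:lenses}. Informally, it says that if the lenses in some collection are spread along each curve over $T$ vertical slabs, then they account for at most about a $T^{-2}$ fraction of all pairs of curves.

We suppose that the best exponent is some $\rho<2$, and study a configuration that attains it. By Rolle's theorem we pass to curves for which the lenses behave like tangencies. We then show that the configuration is extremal at every scale of some interval. Next we group the curves into classes of curves that follow similar paths. Each class is concentrated in few places, so extremality forces it to contain few lenses. Locally, then, each class is a family of pseudo-lines. For two families of pseudo-lines the exponent is $2$, by planar cuttings, and this is a contradiction.

Several ideas are borrowed. The bookkeeping is an elementary version of Hrushovski's coarse dimension \cite{Hru}. Lemma \ref{lem:common} is modelled on the common information of G\'acs and K\"orner \cite{GK}. The study of an extremal configuration at all scales is familiar from work on the Kakeya problem, such as \cite{WZ}. Hierarchies of vertical slabs are used to count lenses in \cite{CZ}. Lemma \ref{lem:rolle} starts from Laguerre's proof of the rule of signs \cite[Part V]{PSz}.

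\section{Preliminaries}

\subsection{Basic Definitions}

A \emph{family} is a finite indexed set of continuous functions on an open interval. Its members are also called \emph{curves}, and different indices may carry the same function. A family is \emph{$s$-intersecting} if the difference of any two members vanishes identically or has at most $s$ zeros. A real number $x$ is \emph{generic} for the family if any two members that agree at $x$ are identical.

\begin{definition}[Lens]
Two curves \emph{form a lens over} an interval $J$ if their difference takes nonzero values of alternating signs at three points $x_1<x_2<x_3$ of $J$.
\end{definition}

\begin{definition}[Chebyshev spaces]\label{defn:chebyshev}
Let $w_1,\dots,w_t$ be positive continuous functions on an open interval, and put $L_j\varphi=(\varphi/w_j)'$. The associated \emph{Chebyshev space} is the $t$-dimensional space of solutions of $L_t\cdots L_1\varphi=0$.
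\end{definition}

These are the extended complete Chebyshev spaces, in factorized form. By a theorem of P\'olya \cite{Pol}, if $\varphi_1,\dots,\varphi_t$ are of class $C^t$ and the Wronskians $W(\varphi_1,\dots,\varphi_j)$, $1\le j\le t$, have no zeros, then $\varphi_1,\dots,\varphi_t$ span a Chebyshev space.

\begin{definition}[Admissible families]
A family is \emph{admissible of order $t$} if one of the following holds:
\begin{enumerate}[label=(\Roman*)]
\item every member is an exponential sum $\sum_i c_ie^{\alpha_ix}$ with at most $t$ terms and real $c_i,\alpha_i$;
\item the family lies in a Chebyshev space of dimension at most $t$.
\end{enumerate}
\end{definition}

By Rolle's theorem, such a family is $s$-intersecting with $s=2t$. The substitution $x\mapsto e^x$ turns $t$-nomials into exponential sums.

\begin{definition}[Separators]\label{defn:separators}
Let $A\subseteq\R$ be finite. Choose one point in each gap between consecutive elements of $A$, and number these points $1,\dots,|A|-1$ in increasing order. The \emph{separator} of two distinct elements of $A$ is the chosen point between them whose number is divisible by the highest power of $2$.
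\end{definition}

When one of the two elements is given, there are only $O(\log|A|)$ possibilities for the separator, namely at most two for each power of $2$.

\subsection{Combinatorial geometry preliminaries}

\begin{theorem}[Crossing lemma for multigraphs \cite{Sze}]\label{thm:crossing}
If a multigraph has $v$ vertices, $e$ edges and edge multiplicity at most $k$, then either $e=O(kv)$ or its crossing number is $\Omega(e^3/(kv^2))$.
\end{theorem}

\begin{theorem}[Cuttings \cite{CEGSW,HP}]\label{thm:cutting}
Consider the graphs of $n$ continuous piecewise linear functions on $\R$, any two of which meet at most once. For every $D\ge1$, the plane can be divided into $O(D^2)$ generalized trapezoids, each of whose interiors meets at most $n/D$ of the graphs.
\end{theorem}

\begin{theorem}[Simplicial partitions \cite{Mat}]\label{thm:simplicial}
Let $2\le k\le n$. Any $n$ points in $\R^d$ can be split into classes of at least $k$ and at most $O(k)$ points, in such a way that every hyperplane meets $O_d((n/k)^{1-1/d})$ of the classes that it does not contain.
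\end{theorem}

We also use the Sauer--Shelah lemma \cite{Sau}: a set system of VC-dimension $d$ on $M$ points has at most $(M+1)^d$ sets.

A set $A$ \emph{splits} a set $S$ if it contains some, but not all, elements of $S$. The set systems in the next lemma are the ABA-free hypergraphs of Keszegh and P\'alv\"olgyi, and their representation by pseudo-lines is from \cite{KP}.

\begin{lemma}[Partitioning ordered set systems]\label{lem:aba}
Let $(A_g)_{g\in B}$ be a finite collection of subsets of $\{1,\dots,M\}$. Suppose that, for all $g,g'$, one of the sets $A_g\setminus A_{g'}$ and $A_{g'}\setminus A_g$ lies entirely before the other. Then, for every $D\ge1$, there is a partition of $\{1,\dots,M\}$ into $O(D^2)$ parts, each of which is split by at most $|B|/D$ of the sets.
\end{lemma}

\begin{proof}
For each $i$, order $B$ lexicographically by the indicator vectors of the sets. Read the coordinates in the order $i,i-1,\dots,1,i+1,\dots,M$, let $1$ precede $0$, and break ties in a fixed way. By the hypothesis, any two elements of $B$ change their order at most once as $i$ grows.

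Represent $g$ by the piecewise linear function whose value at $i$ is its rank in the $i$-th order, extended by constants. The sets containing $i$ form an initial segment of that order. So we can place a point with abscissa $i$ strictly above their graphs and strictly below the others. Apply Theorem \ref{thm:cutting}, move the points slightly into the interiors of the trapezoids, and group them by trapezoid.
\end{proof}

\subsection{Auxiliary Tools}\label{sec:tools}

Our proofs concern sequences of finite configurations, and only exponents matter.

\begin{notation}[Asymptotics]
Fix a non-principal ultrafilter on $\N$. Sets, maps and families depend on an index in $\N$, which we suppress, and so does a real parameter $N\to\infty$. Limits are taken along the ultrafilter. A statement \emph{holds} if it is true for a set of indices in the ultrafilter. The integers $s,t$, and the real numbers that serve as exponents of $N$, do not depend on the index. We write $A\lesssim B$ for $A\le N^{o(1)}B$.
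\end{notation}

Let $E$ be a nonempty set with $|E|\le N^{O(1)}$, equipped with the uniform probability measure. A subset $E'$ is \emph{dense} if $|E'|\gtrsim|E|$. Otherwise $|E'|\le N^{-\eta}|E|$ for some $\eta>0$, and $E'$ is \emph{sparse}. A \emph{variable} is a map $e\mapsto X_e$ defined on $E$.

\begin{definition}[Dimension]
A variable $X$ is \emph{regular of dimension $h(X)$} if it takes $\lesssim N^{h(X)}$ values, each with probability $\lesssim N^{-h(X)}$. When the relevant tuples are regular, we put
\[
h(X|Z)=h(X,Z)-h(Z),\qquad \iota(X;Y|Z)=h(X|Z)+h(Y|Z)-h(X,Y|Z),
\]
and we omit $Z$ if it is constant. We write $h(E)=\lim\log_N|E|$.
\end{definition}

The next three lemmas are routine. They are proved in Appendix \ref{appendix}.

\begin{lemma}[Rules for dimensions]\label{lem:rules}
\leavevmode
\begin{enumerate}[label=(\Roman*),ref=(\Roman*)]
\item\label{rule:dense} A regular variable stays regular, with the same dimension, on every dense subset. A decreasing sequence of dense subsets has a common dense subset. Any countably many variables become regular on a suitable dense subset.
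\item\label{rule:shannon} $h(X)$ is the limit of the Shannon entropy of $X$ divided by $\log N$. Hence $h$ and $\iota$ obey the usual rules for entropy and mutual information.
\item\label{rule:lists} Let $S(x)$ be sets of size $\lesssim N^r$. If $r<h(Y|X)$, then the event $Y\in S(X)$ is sparse.
\item\label{rule:fibre} Given $Z$ and countably many variables $X$, there are fibres of $Z$ of total probability $1-o(1)$ on which every $X$ is regular of dimension $h(X|Z)$. We call these fibres \emph{typical}.
\item\label{rule:glue} Let $E\times_ZE=\{(e,e'):Z_e=Z_{e'}\}$. A regular variable read from either factor keeps its dimension, and $\iota(X_e;Y_{e'}|Z)=0$ on dense subsets of $E\times_ZE$. If $h(X|Z)>0$, then the event $X_e=X_{e'}$ is sparse.
\end{enumerate}
\end{lemma}

By \ref{rule:dense}, we may and do pass to dense subsets without comment, so that all variables and tuples under discussion are regular. The following identity is immediate from the definitions. If $h(Z|X)=h(Z|Y)=a$ and $h(Z|X,Y)=0$, then
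\begin{equation}\label{eqn:identity}
\iota(X;Y)=h(Z)-2a+\iota(X;Y|Z).
\end{equation}

A variable $Z$ is \emph{common} to $X$ and $Y$ if $h(Z|X)=h(Z|Y)=0$. It is \emph{maximal} if, in addition, every common variable $Z'$ defined on a dense subset satisfies $h(Z'|Z)=0$. Maximality survives passing to a dense subset. It also survives appending another common variable to $Z$.

\begin{lemma}[Maximal common variables]\label{lem:common}
Any two variables have a maximal common variable on a suitable dense subset.
\end{lemma}

\begin{lemma}[Sampling]\label{lem:sampling}
Let $f,g,J$ be variables such that each value of $(f,g)$ occurs with $O(1)$ values of $J$. Let $(J_\ell)$ be countably many functions of $J$, including $J$ itself. Let $\beta>0$ satisfy
\[
\beta\ge\iota(f;g)+\max\{h(J|f),h(J|g)\}.
\]
Then there is a set of values of $(f,g,J)$ on which $h(f),h(g)\le\beta$, while $\iota(f;g)$, $h(J_\ell|f)$ and $h(J_\ell|g)$ are unchanged.

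Moreover, suppose that $\lesssim N^{2h(f)-3\beta}$ pairs of distinct values of $f$ are declared forbidden, and likewise for $g$. Then the set can be chosen so that no forbidden pair remains.
\end{lemma}

Our last tool is geometric. It says that curves which are almost the lowest at a given place can share that place only by sharing some information.

\begin{lemma}[Extreme curves]\label{lem:extreme}
Let $f,g$ be variables with values in an $s$-intersecting family, let $x$ be a real variable with $h(x|Z)>0$, and let $\eta>0$. Suppose that the following holds for every $e$ in a dense subset. If $e'$ is uniform in the $Z$-fibre of $e$, then each of the events
\[
f_{e'}(x_e)\le f_e(x_e)\qquad\text{and}\qquad g_{e'}(x_e)\ge g_e(x_e)
\]
has probability at most $N^{-\eta}$. Then, on a dense subset, there is a variable $Y$ with $h(Y|Z)>0$ and $h(Y|f,Z)=h(Y|g,Z)=0$.
\end{lemma}

\begin{proof}
Choose $0<\kappa<\min\{h(x|Z),\eta/(s+1)\}$, and set
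\[
Y_e=\big\lfloor N^{\kappa}\Pr(x_{e'}<x_e)\big\rfloor,
\]
with $e'$ as in the statement. Within a fibre of $Z$, the values of $Y$ correspond to disjoint intervals of the $x$-axis. In a typical fibre each value has probability $\lesssim N^{-\kappa}$, so $h(Y|Z)=\kappa$.

Restrict to a dense set $E'$ of elements that satisfy the hypothesis, and suppose that $h(Y|f,Z)>0$. Take a typical fibre of $Z$ in $E'$. It is dense in the corresponding fibre in $E$. Let $\pi$ be the law of $f$ on the latter. By Lemma \ref{lem:rules}\ref{rule:lists}, the curves that occur in the former with at least $s+1$ values of $Y$ have $\pi$-measure $\gtrsim1$. Hence some $s+1$ values of $Y$ are shared by a set $F$ of curves with $\pi(F)\gtrsim N^{-(s+1)\kappa}$. For $\varphi\in F$, let $x_0(\varphi),\dots,x_s(\varphi)$ be corresponding values of $x$.

Draw $\varphi,\varphi'$ independently from $\pi$ conditioned on $F$. With probability at least $1-N^{(s+1)\kappa-\eta+o(1)}$, we have $\varphi<\varphi'$ at every $x_i(\varphi)$ and $\varphi'<\varphi$ at every $x_i(\varphi')$. Then $\varphi-\varphi'$ changes sign in each of $s+1$ disjoint intervals, which is impossible. The argument for $g$ is symmetric.
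\end{proof}

\section{Lenses and Incidences in Admissible Families}

\begin{definition}[Lens configurations]\label{defn:configuration}
A \emph{configuration} of order $t$ and length $a>0$ consists of the following.
\begin{enumerate}[label=(\Roman*)]
\item A set $E$, with variables $f,g$ that take values in an admissible family of order $t$.
\item For $0\le\ell\le a$, subdivisions $\JJ_\ell$ of a compact interval $J_0$ into finitely many closed intervals, called \emph{slabs}. Here $\JJ_0=\{J_0\}$, and $\JJ_{\ell'}$ refines $\JJ_\ell$ when $\ell'\ge\ell$. The endpoints of the slabs are called \emph{walls}.
\item Variables $J_\ell$ with values in $\JJ_\ell$, such that $J_{\ell'}\subseteq J_\ell$ when $\ell'\ge\ell$.
\end{enumerate}
We require that $f$ and $g$ always form a lens over $J_a$, and that
\begin{equation}\label{eqn:spread}
h(J_\ell|f)=h(J_\ell|g)=\ell\qquad(0\le\ell\le a).
\end{equation}
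\end{definition}

The slabs are nested, so it suffices to check \eqref{eqn:spread}, including regularity, for a countable dense set of $\ell$ that contains $0$ and $a$. Two curves form lenses over at most $2t$ slabs of one subdivision, so $h(J_\ell|f,g)=0$. Sufficiently small perturbations of the curves and the walls preserve all the lenses.

\begin{theorem}[Density of spread lenses]\label{thm:lenses}
Every configuration of length $a$ satisfies $\iota(f;g)\ge2a$.
\end{theorem}

In other words, the values of $(f,g)$ make up a fraction $\lesssim N^{-2a}$ of all pairs consisting of a value of $f$ and a value of $g$.

\subsection{Turning lenses into near-tangencies}

Two curves may cross three times in a short slab, and then they look transversal from a distance. The next lemma removes this possibility.

\begin{lemma}\label{lem:rolle}
Every configuration can be replaced by one of the same order and length, with no larger $\iota(f;g)$, for which the following holds. There are a number $b\in(0,a]$, a real variable $x$, and a map $\varphi\mapsto\varphi^*$ from the curves to an admissible family of order $t$, such that
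\begin{enumerate}[label=(\Roman*)]
\item all walls are generic for the new family;
\item for each $\ell\in(0,b]$, we have $f^*>g^*$ at both endpoints of $J_\ell$;
\item $x$ lies in the interior of $J_b$, and $f^*(x)<g^*(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find linear operators $D_0=\mathrm{id},D_1,\dots,D_p$, with $p=O_t(1)$, that have three properties:
\begin{enumerate}[label=(\alph*)]
\item each $D_j$ maps the curves to an admissible family of order $t$;
\item if $D_j(f-g)$ has three sign changes on an interval, then $D_{j+1}(f-g)$ has at least two there;
\item for each $\ell>0$, the function $D_p(f-g)$ does not change sign on $J_\ell$.
\end{enumerate}
For a Chebyshev space we take $D_j=L_j\cdots L_1$. Then (b) is the mean value theorem, and the last operator annihilates the space.

Now consider exponential sums. Use separate copies of the family for $f$ and for $g$. Perturb the curves so that none is zero and no exponent occurs in both copies. Let $A$ be the set of all exponents that occur.

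For a given pair $(f,g)$, list the exponents of $f-g$ in increasing order, and cut the list into maximal runs that come from the same curve. This gives $f-g=B_1+\dots+B_r$ with $2\le r\le2t$, where each $B_k$ is a subsum of $f$ or of $-g$. Let $\lambda_k$ be the separator in $A$ of the last exponent of $B_k$ and the first exponent of $B_{k+1}$. One of these exponents belongs to $f$ and the other to $g$. Therefore $\Lambda=(\lambda_1,\dots,\lambda_{r-1})$ is common to $f$ and $g$. Pass to a typical fibre of $\Lambda$. This preserves \eqref{eqn:spread} and lowers $\iota(f;g)$ by $h(\Lambda)\ge0$.

Let $M$ be a large constant depending on $t$. For $\mu\in\{0,\dots,M\}^{r-1}$, put $L^\mu=\prod_i(\frac{d}{dx}-\lambda_i)^{\mu_i}$. No $\lambda_i$ lies in $A$. So $L^\mu$ maps each nonempty subsum of a curve to a nonzero exponential sum, and these sums have $O_t(1)$ zeros in total for each curve. By \eqref{eqn:spread} and Lemma \ref{lem:rules}, we may assume that, for each $\ell>0$, no $L^\mu B_k$ has a zero in $J_\ell$.

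Fix $y\in J_a$, and write $B_k=\sum_\alpha c_\alpha e^{\alpha x}$. The exponents of $B_k$ are smaller than $\lambda_i$ exactly when $i\ge k$. Hence
\[
L^\mu B_k(y)=(-1)^{\mu_k+\dots+\mu_{r-1}}S_k(\mu),\qquad
S_k(\mu)=\sum_\alpha c_\alpha e^{\alpha y}\prod_i|\alpha-\lambda_i|^{\mu_i}.
\]
As a function of any one $\mu_i$, the quantity $S_k$ is an exponential sum with at most $t$ terms, so it changes sign at most $t-1$ times. Thus some $S_k$ changes sign among the vertices of only $O_t(M^{r-2})$ of the $M^{r-1}$ unit cubes of the grid. For large $M$, there is a unit cube on whose vertices every $S_k$ has constant sign.

On that cube, whether $L^\mu B_k(y)$ and $L^\mu B_{k+1}(y)$ have the same sign depends only on the parity of $\mu_k$, and changes with it. So at one vertex $\mu$ all the $L^\mu B_k(y)$ have the same sign. They keep this sign on $J_\ell$ for each $\ell>0$, and therefore $L^\mu(f-g)$ has no zero there. On a dense subset the vertex $\mu$ is constant. We obtain $D_1,\dots,D_p$ by applying the factors of $L^\mu$ one at a time. Property (b) follows from $\varphi'-\lambda\varphi=e^{\lambda x}(e^{-\lambda x}\varphi)'$.

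We now treat both cases together. Move the walls slightly so that they are generic for all $p+1$ families. On a dense subset, for each $j$ and each rational $\ell\in(0,a]$, the statement ``$D_jf$ and $D_jg$ form a lens over $J_\ell$'' is either always true or always false. Let $j$ be the largest index for which it is true for some $\ell$, and let $b$ be such an $\ell$. The index $0$ qualifies, and $j<p$ by (c).

Put $\varphi^*=D_j\varphi$. By (b), the difference $f^*-g^*$ has at most two sign changes on $J_\ell$ for each $\ell>0$. It has two inside $J_b$. So it has one sign at the endpoints of all $J_\ell$ with $0<\ell\le b$, and the opposite sign at some interior point $x$ of $J_b$. Pass to a dense subset on which the first sign is constant, and exchange $f$ and $g$ if it is negative.
\end{proof}

\subsection{Lenses between two families of pseudo-lines}

\begin{proposition}\label{prop:pseudolines}
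Let $f,g$ take values in an $s$-intersecting family, and let $J$ take values among the slabs of one subdivision of an interval $J_0$, with generic walls. Suppose that
\begin{enumerate}[label=(\Roman*)]
\item $f>g$ on $J_0\setminus\operatorname{int}J$, and $f(x)<g(x)$ at some point $x\in J$;
\item no two values of $f$, and no two values of $g$, form a lens over $J_0$.
\end{enumerate}
If $h(J|f)\ge\tau$ and $h(J|g)\ge\tau$, where $\tau>0$, then $\iota(f;g)\ge2\tau$.
\end{proposition}

\begin{proof}
We prove two claims under (I), (II) and the assumption $h(J|f)\ge\tau$.

\emph{Claim 1. If $h(J|g)>0$, then $\iota(f;g)\ge\tau$.}

On $E\times_gE$, write $(f_i,J_i,x_i)$, $i=1,2$, for the variables of the two factors. The event $J_1=J_2$ is sparse, so we may assume that $J_1$ lies to the left of $J_2$.

Suppose that $h(J_1|f_1,f_2)$ and $h(J_2|f_1,f_2)$ are both positive. By Lemma \ref{lem:rules}\ref{rule:glue}, there are two elements with the same $(f_1,f_2)$, whose remaining data $(g,J_i,x_i)$ and $(g',J_i',x_i')$ satisfy $J_1\ne J_1'$ and $J_2\ne J_2'$. By (I), we have $f_1<f_2$ at $x_1$ and $x_1'$, and $f_2<f_1$ at $x_2$ and $x_2'$. Since $x_1<x_2$ and $f_1-f_2$ changes sign only once, both $x_1,x_1'$ precede both $x_2,x_2'$. Also by (I), we have $g>f_i>g'$ at $x_i$ and $g'>f_i>g$ at $x_i'$. So $g-g'$ changes sign twice, contrary to (II).

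Thus one of the two dimensions is zero, say $h(J_1|f_1,f_2)=0$. Since $\iota(f_1,J_1;f_2|g)=0$, we get
\[
\tau\le h(J_1|f_1)=\iota(J_1;f_2|f_1)\le\iota(f_1,J_1;f_2)\le\iota(g;f_2)=\iota(f;g).
\]

\emph{Claim 2. If $h(J|g)>2\kappa>0$, then there is a function $W$ of $f$ such that, on a dense subset, $\iota(W;g)\ge\kappa$ and $h(W|g)\le\kappa$.}

Let $R$ and $B$ be the sets of values of $f$ and of $g$. Order $R$ by height at the left endpoint of $J_0$. For $\gamma\in B$, let $A_\gamma$ be the set of $\varphi\in R$ such that $\varphi>\gamma$ at every wall.

We check the hypothesis of Lemma \ref{lem:aba}. Let $\gamma,\gamma'\in B$. By (II), after exchanging them if necessary, there is a point $x_*$ with $\gamma\ge\gamma'$ to its left and $\gamma\le\gamma'$ to its right. Let $\varphi\in A_\gamma\setminus A_{\gamma'}$ and $\varphi'\in A_{\gamma'}\setminus A_\gamma$. At some wall we have $\gamma<\varphi\le\gamma'<\varphi'$, and this wall is to the right of $x_*$. At another wall we have $\gamma'<\varphi'\le\gamma<\varphi$, and this wall is to the left of $x_*$. Since $\varphi-\varphi'$ changes sign only once, $\varphi'$ precedes $\varphi$ in $R$.

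Apply Lemma \ref{lem:aba} with $D=N^\kappa$, and let $W$ be the part that contains $f$. Then $h(W)\le2\kappa$. If $A_g$ splits $W$ on a dense subset, then $h(g|W)\le h(g)-\kappa$ there. Hence $\iota(W;g)\ge\kappa$ and $h(W|g)=h(W)-\iota(W;g)\le\kappa$, as claimed.

Otherwise, since $f\in A_g$, we have $W\subseteq A_g$ on a dense subset. We show that this is impossible. Pass to a typical fibre of $W$. There $h(J|f)$ and $h(J|g)$ are still positive, and every value of $f$ is above every value of $g$ at every wall. Let $Z$ be a maximal common variable of $f$ and $g$, and choose $\eta>0$ smaller than both $h(J|f,Z)=h(J|f)$ and $h(J|g,Z)=h(J|g)$.

A value of $f$ can dip below a value of $g$ in at most $s$ slabs. Hence, for given values of $g$ and $Z$, there are at most $sN^\eta$ slabs in which a random $f_{e'}$ from that $Z$-fibre dips below $g$ with probability greater than $N^{-\eta}$. The event that $J$ is such a slab is sparse, by Lemma \ref{lem:rules}\ref{rule:lists}. Since $f_{e'}(x_e)\le f_e(x_e)$ implies $f_{e'}(x_e)<g_e(x_e)$, the first hypothesis of Lemma \ref{lem:extreme} holds outside a sparse set. So does the second, by symmetry. Moreover $h(x|Z)\ge h(J|Z)>0$. That lemma yields a common variable $Y$ with $h(Y|Z)>0$, which contradicts maximality.

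To finish, fix a small $\kappa>0$, apply Claim 2, and pass to a typical fibre of $W$. This keeps $h(J|f)$, lowers $h(J|g)$ by at most $\kappa$, and lowers $\iota(f;g)$ by $\iota(W;g)\ge\kappa$. Do this $\lfloor\tau/\kappa\rfloor-2$ times, and then apply Claim 1. We obtain $\iota(f;g)\ge2\tau-3\kappa$ for the original variables. Now let $\kappa\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lenses}}

Fix $t$ and put $s=2t$. Let $\rho\ge0$ be the infimum of $\iota(f;g)/a$ over all configurations of order $t$, with all choices of the parameter $N$. Suppose that $\rho<2$, and fix $\theta\in(0,1/2)$ with
\begin{equation}\label{eqn:theta}
2(1-2\theta)>\rho.
\end{equation}

\subsubsection*{Step 1: An extremal configuration}
Take configurations $E^1,E^2,\dots$ whose ratios are below $2$ and tend to $\rho$. Replacing $N$ by $N^a$, we may assume that each has length $1$. By Lemma \ref{lem:sampling} with $\beta=3$, we may also assume that $h(E^j)\le6$.

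Form a new configuration by using $E^j$, with its own $N$, where $j$ tends to infinity slowly with the index. We choose $j$ so slowly that $N\to\infty$, and that the $o(1)$ terms are at most $1/j$ for the size of $E^j$ and for the variables $f$, $g$, $(f,g)$, $(f,J_\ell)$, $(g,J_\ell)$, where $\ell$ runs over the first $j$ rationals of $[0,1]$. The result has length $1$ and $\iota(f;g)=\rho$. Apply Lemma \ref{lem:rolle} to it, obtaining $b$, $x$ and the starred curves. We still have $\iota(f;g)=\rho$.

For $u\in(0,b)$, let $Z_u$ be a maximal common variable of $(f,J_u)$ and $(g,J_u)$, with $J_u$ as one of its components. We construct $Z_u$ at once for all rational $u$, and for finitely many other $u$ when they are needed. Note that
\[
h(Z_u|f)=h(Z_u|g)=u,\qquad h(Z_u|f,g)=0.
\]
If $u<v$, then $h(Z_u|Z_v)=0$ by maximality. So we may append $Z_u$ to $Z_v$ whenever we use both.

A typical fibre of $Z_u$ is a configuration of length $1-u$, with slabs $J_{u+\ell}$. Hence $\iota(f;g|Z_u)\ge\rho(1-u)$, and \eqref{eqn:identity} gives
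\begin{equation}\label{eqn:upper}
h(Z_u)\le(2+\rho)u.
\end{equation}

From now on, \emph{all geometric statements refer to the starred curves}, and we drop the stars. The variables $f$ and $g$ keep their values as indices, so no dimension changes.

\subsubsection*{Step 2: The fibres of $Z_u$ contain many lenses}
At each endpoint of $J_u$, take the separator of the heights of $f$ and $g$ within the set of heights of all the curves. It is common to $(f,J_u)$ and $(g,J_u)$, and we append it to $Z_u$. Then
\begin{equation}\label{eqn:walls}
f_e>g_{e'}\text{ at both endpoints of }J_u,\quad\text{for all }(e,e')\in E\times_{Z_u}E.
\end{equation}
Let $E_u$ be the set of $(e,e')\in E\times_{Z_u}E$ such that $f_e<g_{e'}$ somewhere in $J_u$. For these pairs, $f_e$ and $g_{e'}$ form a lens over $J_u$.

\emph{The set $E_u$ is dense.} Suppose not. By Markov's inequality, there is $\eta>0$ such that, for most $e$, each of the events $(e,e')\in E_u$ and $(e',e)\in E_u$ has probability at most $N^{-\eta}$ over $e'$ in the fibre of $e$. Since $f_e(x_e)<g_e(x_e)$, these events contain the two events of Lemma \ref{lem:extreme}. Also $h(x|Z_u)\ge h(J_b|f,Z_u)=b-u>0$. That lemma now contradicts the maximality of $Z_u$. The same argument applies after passing to any dense subset of $E$, or after appending common variables to $Z_u$.

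Let $u<v<b$, and consider $E_v$ with the variables $f=f_e$ and $g'=g_{e'}$. A typical fibre of $Z_u$ in $E_v$ is a configuration of length $v-u$. We have $\iota(f;g'|Z_v)=0$. We also have $h(Z_v|f,g')=0$, because $f$ and $g'$ form a lens over $J_v$. Applying \eqref{eqn:identity} in the fibre gives
\begin{equation}\label{eqn:window-info}
h(Z_v)-h(Z_u)-2(v-u)=\iota(f;g'|Z_u)\ge\rho(v-u).
\end{equation}
Let $u\to0$ and compare with \eqref{eqn:upper}. We conclude that
\begin{equation}\label{eqn:linear}
h(Z_v)=(2+\rho)v\qquad(0<v<b),
\end{equation}
and that equality holds in \eqref{eqn:window-info}.

\subsubsection*{Step 3: Classes of curves}
Fix a rational $u\in(0,b/2)$ with $16(s+1)u\le\theta^{s+1}b/4$. We construct a function $c$ of $f$ such that
\begin{equation}\label{eqn:class}
h(c)\le8(s+1)u,\qquad\iota(c;Z_v)\ge u/3\quad\text{for }u\le v<b.
\end{equation}

Let $\pi$ be the law of $f$, and put $M=N^{u/2}$. For a fixed curve, consider in each slab of $\JJ_u$ the $\pi$-measure of the curves that cross it there. These measures add up to at most $s$. By \eqref{eqn:spread} and Lemma \ref{lem:rules}\ref{rule:lists}, after discarding a sparse set, the curves that cross $f$ or $g$ in $J_u$ have $\pi$-measure at most $1/M$.

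Let $\xi$ be the left endpoint of $J_u$. Since $f(x)<g(x)$, every curve $\psi$ with $g(\xi)\le\psi(\xi)\le f(\xi)$ crosses $f$ or $g$ in $J_u$. These curves therefore have measure at most $1/M$. Put
\[
q(\varphi)=\big\lfloor M\,\pi\{\psi:\psi(\xi)<\varphi(\xi)\}\big\rfloor,\qquad Q=(J_u,q(f)).
\]
Then $|q(f)-q(g)|\le1$, so $Q$ is common to $(f,J_u)$ and $(g,J_u)$. Hence $h(Q|Z_u)=0$ and $h(Q)\le4u$.

To each value of $Q$, attach the shortest closed vertical segment that contains the points $(\xi,f_e(\xi))$ for all $e$ with that value. The curves meeting this segment have measure at most $2/M$. Indeed, those through its top endpoint have measure at most $1/M$ by the preceding paragraph, and the others have measure at most $1/M$ by the definition of $q$.

Let $c$ be the set of those values of $Q$ whose segments meet $f$. The mean of $|c|$ is $\lesssim N^{h(Q)-u/2}$, so $|c|\le N^{h(Q)-u/3}$ outside a sparse set. Since $Q\in c$, we get $h(Q|c)\le h(Q)-u/3$. This proves the second part of \eqref{eqn:class}.

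For the first part, consider the sets of points lying below a curve, either weakly or strictly. Each of these two set systems has VC-dimension at most $s+1$. Indeed, two points with the same abscissa cannot be shattered, and the two alternating patterns on $s+2$ points would give two curves with $s+1$ crossings. The set $c$ is determined by the lower endpoints weakly below $f$ and the upper endpoints strictly below $f$. By the Sauer--Shelah lemma, $h(c)\le2(s+1)h(Q)\le8(s+1)u$.

In the same way, we obtain a function $c'$ of $g$ that satisfies \eqref{eqn:class}.

The function $\Phi(v)=h(c|Z_v)+h(c'|Z_v)$ is non-increasing on the rationals of $(0,b)$, with values in $[0,\theta^{s+1}b/4]$. Extend it monotonically to $(0,b)$. By Lebesgue's theorem on monotone functions, there is a point $v\in(b/2,b)$ at which $\Phi$ is differentiable and $|\Phi'(v)|<\theta^{s+1}$. We fix this $v$. At a level constructed later, the corresponding sum lies between the one-sided limits of $\Phi$. Thus, for all sufficiently small $w>0$,
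\begin{equation}\label{eqn:leak}
\iota(c;Z_{v+w}|Z_v)+\iota(c';Z_{v+w}|Z_v)\le\theta^{s+1}w.
\end{equation}

\subsubsection*{Step 4: A class contains few lenses}
Pass to a dense subset on which the fibres of $(f,c,Z_v)$ have the same size up to a factor of $2$. In $E\times_{(c,Z_v)}E$, consider the event that $f_e$ and $f_{e'}$ form a lens over $J_v$. If this event were dense, a typical fibre of $c$ in it would be a configuration of length $v$. By \eqref{eqn:identity}, \eqref{eqn:linear} and \eqref{eqn:class}, we would have
\[
\iota(f_e;f_{e'}|c)=h(Z_v|c)-2v\le\rho v-u/3,
\]
contrary to the definition of $\rho$.

So the event is sparse. By Markov's inequality, after discarding a sparse set of fibres, there is $\eta>0$ such that
\begin{equation}\label{eqn:few}
\begin{gathered}
\text{in each fibre of $(c,Z_v)$, at most $N^{2h(f|c,Z_v)-\eta}$ pairs}\\
\text{of values of $f$ form a lens over $J_v$.}
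\end{gathered}
\end{equation}
This bound is inherited by subsets. Decreasing $\eta$ if necessary, we arrange the same for $g$ and $c'$.

\subsubsection*{Step 5: The contradiction}
Choose $0<w\le\eta/20$ so small that $v+w<b$ and \eqref{eqn:leak} holds. Put
\[
v_i=v+(1-\theta^i)w\qquad(0\le i\le s+1).
\]
We may assume that each of $Z_{v_0},\dots,Z_{v_{s+1}},Z_{v+w}$ has the preceding ones as components. Work in the set $E_{v+w}$ of Step 2, with $f=f_e$ and $g'=g_{e'}$. We evaluate $c$ at $f$, and $c'$ at $g'$.

The difference $f-g'$ has at most $s$ zeros. So one of the $s+1$ sets $J_{v_i}\setminus J_{v_{i+1}}$, $0\le i\le s$, contains none. On a dense subset the index $i$ is constant. Write
\[
J=J_{v_{i+1}},\qquad r=v+w-v_i=\theta^iw,\qquad W=(Z_{v_i},c,c').
\]
By \eqref{eqn:walls} at the level $v_{i+1}$, we have $f>g'$ on $J_{v_i}\setminus\operatorname{int}J$. Also $f<g'$ somewhere in $J_{v+w}\subseteq J$.

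We need three estimates on a typical fibre of $W$. First, $c$ is a function of $f$, and $c'$ is a function of $g'$. So equality in \eqref{eqn:window-info} gives
\begin{equation}\label{eqn:final-info}
\iota(f;g'|W)\le\iota(f;g'|Z_{v_i})=\rho r.
\end{equation}
Second, $\iota(f;c'|Z_{v+w})=0$. Together with \eqref{eqn:leak}, this gives
\[
\iota(J;c'|f,Z_{v_i})\le\iota(f,Z_{v+w};c'|Z_{v_i})=\iota(Z_{v+w};c'|Z_{v_i})\le\theta^{s+1}w\le\theta r.
\]
Since $h(J|f,Z_{v_i})=(1-\theta)r$, we obtain, by symmetry,
\begin{equation}\label{eqn:final-spread}
(1-2\theta)r\le h(J|f,W)\le r,\qquad(1-2\theta)r\le h(J|g',W)\le r.
\end{equation}
Third, by \eqref{eqn:linear},
\[
h(f|W)\ge h(f|c,c',Z_{v+w})=h(f|c,Z_{v+w})\ge h(f|c,Z_v)-4w.
\]
So, by \eqref{eqn:few}, at most $N^{2h(f|W)-9w}$ pairs of values of $f$ in the fibre form a lens over $J_{v_i}$. The same holds for $g'$.

Declare these pairs forbidden, and apply Lemma \ref{lem:sampling} to the fibre with $\beta=3w$. This is allowed by \eqref{eqn:final-info} and \eqref{eqn:final-spread}. The resulting set satisfies the hypotheses of Proposition \ref{prop:pseudolines} on the interval $J_{v_i}$, with $\tau=(1-2\theta)r$. Therefore $\rho r\ge2(1-2\theta)r$, which contradicts \eqref{eqn:theta}. \qed

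\subsection{Proofs of Theorem \ref{thm:fewnomials} and Theorem \ref{thm:chebyshev}}

It suffices to prove \eqref{eqn:main} for distinct members of an admissible family of order $t$. Suppose that it fails for some $t$ and $\eps$. Take a sequence of counterexamples in which the required constant tends to infinity. Put $N=m+n$, $\mu=\lim\log_Nm$ and $\nu=\lim\log_Nn$.

Let $E$ be the set of arcs $(f,P)$, where $f$ is a curve and $P$ is a pair of consecutive points of $\PP$ on its graph. Then $|E|\ge I(\PP,\Gamma)-n$, so
\begin{equation}\label{eqn:counter}
h(E)\ge\eps+\max\Big\{\frac{2\mu+2\nu}3,\ \frac\mu3+\nu,\ \mu\Big\}.
\end{equation}

Take a compact interval that contains the abscissae of the incident points. Bisect it repeatedly, with walls that avoid these abscissae and divide them as evenly as possible, until each slab contains only one of them. The depth is at most $\log_2N+1$. On a dense subset of $E$, the last slab that contains both abscissae of $P$ has a fixed depth $k$. This slab and $f$ determine the arc, because only one arc of $f$ passes over the wall that bisects the slab.

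For $u\in[0,1]$, let $J(u)$ be the ancestor of this slab at depth $\lfloor uk\rfloor$. Make the variables regular for rational $u$. The function $u\mapsto h(J(u)|f)$ is non-decreasing and $1$-Lipschitz, and by nesting it is then defined for all $u$. It runs from $0$ to
\[
a:=h(E)-h(f)>0.
\]
For $0\le\ell\le a$, put $J_\ell=J(u)$, where $u$ is the least number with $h(J(u)|f)=\ell$. These slabs are functions of $P$.

The arcs form a drawing of a multigraph on $\PP$, with edge multiplicity $\lesssim N^{h(E)-h(P)}$ and with $\lesssim N^{2h(f)}$ crossings. By Theorem \ref{thm:crossing},
\begin{equation}\label{eqn:szekely}
h(P)\le\max\{\mu,\ 2\mu-2a\}.
\end{equation}
Suppose first that $h(f|P)=0$. Then $h(E)=h(P)$. Since $a\ge h(E)-\nu$, we get $h(E)\le\mu$ or $3h(E)\le2\mu+2\nu$. Both contradict \eqref{eqn:counter}.

So $h(f|P)>0$. On $E\times_PE$, let $f$ and $g$ be the curves of the two factors. They are distinct outside a sparse set. Then $f-g$ vanishes at the two abscissae of $P$, and is nonzero at some point between them. On a dense subset, and after exchanging the factors if necessary, it is negative there.

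Add one sufficiently small positive multiple of $\omega$ to every value of $f$, where $\omega=1$ for exponential sums and $\omega=w_1$ for a Chebyshev space. Now $f$ and $g$ always form a lens over $J_a$. We have obtained a configuration of order $t+1$ and length $a$.

Two distinct curves of $\Gamma$ share at most $2t$ points, so $h(P|f,g)=0$. By \eqref{eqn:identity} and Theorem \ref{thm:lenses},
\[
h(P)-2a=\iota(f;g)\ge2a.
\]
With \eqref{eqn:szekely}, this gives $\mu\ge3a$. Hence $h(E)=h(f)+a\le\nu+\mu/3$, which again contradicts \eqref{eqn:counter}. \qed

\section{Applications}\label{sec:applications}

\subsection{Linear Families of Definable Functions}

\begin{theorem}[Sharir--Zahl type bound]\label{thm:definable}
Let $d\ge2$, and let $V$ be a $d$-dimensional vector space of functions on an interval. Suppose that $V$ is a Chebyshev space, or that its members are definable in an o-minimal expansion of the real field. Let $\Gamma$ consist of $n$ graphs of members of $V$, any two of which have finite intersection. Then, for every $\eps>0$,
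\[
I(\PP,\Gamma)=O_{V,\eps}\Big((m+n)^{\eps}\big(m^{\frac{d}{3d-3}}n^{\frac{3d-4}{3d-3}}+m^{2/3}n^{2/3}+m+n\big)\Big).
\]
\end{theorem}

For example, $V$ may consist of the functions $F(x,q_1(x),\dots,q_r(x))$, where $q_1,\dots,q_r$ is a Pfaffian chain and $F$ is a polynomial of bounded degree.

\subsection{Fewnomials Through Many Points}

\begin{corollary}[of Theorem \ref{thm:fewnomials}]\label{cor:rich}
Let $\eps>0$ and $T\ge\max\{2t,m^{1/3+\eps}\}$. The number of $t$-nomials whose graphs contain at least $T$ points of $\PP$ is
\[
O_{t,\eps}\Big(m^{\eps}\Big(\frac{m^2}{T^3}+\frac mT\Big)\Big).
\]
\end{corollary}

\subsection{Discussion}\label{sec:discussion}

\subsubsection{Comparison and sharpness}
The first term in Theorem \ref{thm:definable} equals $n(m^d/n)^{1/(3d-3)}$. Apart from the $\eps$, the first term in Theorem \ref{thm:SZ} equals $n(m^d/n)^{2/(5d-4)}$. Ours is smaller whenever $d\ge3$ and $n<m^d$.

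Lines are graphs of $2$-nomials, so \eqref{eqn:main} is optimal up to the $\eps$ when $t\ge2$ and $m\ge n$. For the other range, we use a construction of Elekes \cite{Ele}. Take the grid $\{1,\dots,T\}\times\{1,\dots,3AT^2\}$ and the parabolas $y=c_2x^2+c_1x+c_0$ with integer coefficients $1\le c_j\le AT^{2-j}$. Here $m=3AT^3$ and $n=A^3T^3$, and each parabola contains $T$ points. This shows that Theorem \ref{thm:definable} is optimal up to the $\eps$ for $d=3$. It also shows that, for $t\ge3$, the threshold $m^{1/3}$ in Corollary \ref{cor:rich} cannot be lowered.

\subsubsection{What remains open}
Apart from the bound on pairwise intersections, the proof of Theorem \ref{thm:lenses} uses the form of the curves only in Lemma \ref{lem:rolle}. We do not know an analogue of that lemma for an arbitrary definable family, or for Pfaffian curves given by implicit equations. For those, the problem of \cite{MS} is not settled here. For fewnomials with $m$ much smaller than $n$, the term $m^{1/3}n$ is not optimal, and \eqref{eqn:pach-sharir} is eventually better. Finally, \eqref{eqn:spread} requires the lenses to be spread in the same way along both curves. So Theorem \ref{thm:lenses} does not by itself bound the number of cuts needed to turn the curves into pseudo-segments.

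\subsection{Proofs of Theorem \ref{thm:definable} and Corollary \ref{cor:rich}}

\begin{proof}[Proof of Theorem \ref{thm:definable}]
We first reduce the definable case to the Chebyshev case. Fix a basis of $V$. By o-minimality, we can remove finitely many abscissae so that, on each remaining open interval, the basis is of class $C^d$ and the Wronskian of each subset of it is either identically zero or nowhere zero. The removed abscissae carry $O_V(n)$ incidences.

On one such interval, choose a maximal sequence of basis functions whose initial Wronskians are nowhere zero. Every other basis function has zero Wronskian with this sequence, and so lies in its span. Thus $V$ restricts to a Chebyshev space of dimension at most $d$, or to zero. The curves of $\Gamma$ remain distinct on the interval.

It therefore suffices to treat distinct members of a Chebyshev space of dimension at most $d$. If $m\ge n$, use Theorem \ref{thm:chebyshev}. If $m<n$, regard the curves as points of $\R^d$. The curves through a given point of $\PP$ then lie in a hyperplane. Apply Theorem \ref{thm:simplicial} with
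\[
k=\max\big\{2,(m^d/n)^{1/(d-1)}\big\}.
\]
Fewer than $d$ points of $\PP$ lie on all the curves of a class, so such points contribute $O(n)$ incidences in total. Let $m_i$ be the number of points of $\PP$ that lie on some, but not all, curves of the $i$-th class. Then
\[
\sum_im_i=O\big(m(n/k)^{1-1/d}\big)=O(n).
\]
So the $O(n/k)$ classes have $m_i=O(k)$ on average. By Theorem \ref{thm:chebyshev} and concavity, they contribute $O\big((m+n)^\eps(n/k)k^{4/3}\big)$ incidences. Substituting the value of $k$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rich}]
Let $n$ be the number of these $t$-nomials. Two distinct $t$-nomials agree at no more than $2t-1$ points, so $n\le m^{2t}$. We may assume that $m$ is large. Theorem \ref{thm:fewnomials}, applied with $\eps/(4t)$, gives
\[
nT=O_{t,\eps}\big(m^{\eps/2}(m^{2/3}n^{2/3}+m^{1/3}n+m)\big).
\]
Since $T\ge m^{1/3+\eps}$, the middle term can be absorbed on the left. Solving for $n$ finishes the proof.
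\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:rules}, \ref{lem:common} and \ref{lem:sampling}}\label{appendix}

We use the following diagonal principle. Suppose that the statements $S_1,S_2,\dots$ all hold. At a given index, let $j$ be the largest integer, not exceeding the index, such that $S_1,\dots,S_j$ are true there. Then $j\to\infty$ along the ultrafilter. This is what we mean by letting $j$ tend to infinity \emph{slowly}.

\begin{proof}[Proof of Lemma \ref{lem:rules}]
\ref{rule:dense} Passing to a dense subset creates no new values, and multiplies probabilities by at most $N^{o(1)}$. This gives the first assertion. For the second, let $E^1\supseteq E^2\supseteq\cdots$ be dense. Take $E^j$, with $j\to\infty$ so slowly that $|E^j|\ge N^{-1/j}|E|$. For the third, sort the fibres of a variable by size into $O(\log N)$ dyadic ranges, and keep the most probable range. Do this for each variable in turn, and use the second assertion.

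\ref{rule:shannon} Entropy is at most the logarithm of the number of values, and at least minus the logarithm of the largest probability.

\ref{rule:lists} The event involves $\lesssim N^{h(X)+r}$ values of $(X,Y)$, each of probability $\lesssim N^{-h(X,Y)}$.

\ref{rule:fibre} Fix $\delta>0$. The fibres of probability less than $N^{-h(Z)-\delta}$ form a sparse set. So do the fibres on which $X$ takes more than $N^{h(X|Z)+\delta}$ values, since there are $\lesssim N^{h(Z)-\delta}$ of them. On every other fibre, each value of $X$ has conditional probability $\lesssim N^{-h(X|Z)+\delta}$. Apply this with $\delta=1/j$ to the first $j$ variables, and let $j\to\infty$ slowly.

\ref{rule:glue} By regularity and the Cauchy--Schwarz inequality, $|E\times_ZE|=|E|^2N^{-h(Z)+o(1)}$. Each $e$ has $\lesssim|E|N^{-h(Z)}$ partners, which gives the first assertion. Each value of $(X_e,Y_{e'},Z)$ has probability $\lesssim N^{h(Z)-h(X,Z)-h(Y,Z)}$. Hence $\iota(X_e;Y_{e'}|Z)\le0$, and equality follows from \ref{rule:shannon}. For the last assertion, take $Y=X$ and sum this probability over the $\lesssim N^{h(X,Z)}$ values with $X_e=X_{e'}$.
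\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:common}]
Start with $E^1=E$ and a constant variable $Z_1$. Given $E^j$ and $Z_j$, let $\sigma_j\le h(E)$ be the supremum of the dimensions of common variables on dense subsets of $E^j$. Choose a dense set $E^{j+1}\subseteq E^j$ and a common variable $Z_{j+1}$ on it with $h(Z_{j+1})\ge\sigma_j-1/j$. We may append $Z_j$ to $Z_{j+1}$.

Take $Z=Z_j$ on $E^j$, with $j\to\infty$ slowly. We require that $|E^j|\ge N^{-1/j}|E|$, and that $(X,Z_j)$ and $(Y,Z_j)$ take at most $N^{h(X)+1/j}$ and $N^{h(Y)+1/j}$ values respectively. Then $Z$ is common, and it determines each fixed $Z_j$. If $Z'$ is common on a dense subset, then $h(Z',Z_{j+1})\le\sigma_j$. Hence $h(Z'|Z)\le h(Z'|Z_{j+1})\le1/j$ for every $j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sampling}]
Pass to a dense subset on which the fibres of $(f,g,J)$ have the same size up to a factor of $2$. Then replace $E$ by the set of values of $(f,g,J)$. The dimensions in the statement do not change, and now $h(E)=h(f,g)$. Include the constant variable among the $J_\ell$.

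We reduce $h(f)$ first. If $h(f)\le\beta$, there is nothing to do, and the number of forbidden pairs of values of $f$ is $\lesssim N^{-\beta}$, hence zero. Otherwise, keep each value of $f$ independently with probability $p=N^{\beta-h(f)}$, and let $E'$ be the set of surviving triples. Each value of $f$ accounts for $\lesssim|E|N^{-h(f)}$ triples. By Chebyshev's inequality, $|E'|=(1+o(1))p|E|$ with probability $1-o(1)$.

The fibres of $(f,J_\ell)$ do not grow, and the expected number of them is multiplied by $p$. By Markov's inequality, with probability $1-o(1)$ this variable is regular on $E'$, and its dimension has dropped by $h(f)-\beta$.

A fibre of $(g,J_\ell)$ has size $\lesssim N^{h(f)-\iota(f;g)-h(J_\ell|g)}$, and each value of $f$ contributes $O(1)$ elements to it. Its expected size in $E'$ is therefore $\lesssim N^{\beta-\iota(f;g)-h(J_\ell|g)}$, and this exponent is nonnegative. By Chernoff's bound, with probability $1-o(1)$ all these fibres satisfy the same estimate. So $(g,J_\ell)$ is regular on $E'$ with unchanged dimension.

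The expected number of surviving forbidden pairs of values of $f$ is $\lesssim N^{-\beta}$. We can thus choose $E'$ with no such pair, and with the above properties for the first $j$ variables $J_\ell$, where $j\to\infty$ slowly. On $E'$ we have $h(f)=\beta$, while $h(g)$, $\iota(f;g)$, $h(J_\ell|f)$ and $h(J_\ell|g)$ are unchanged. Now repeat the argument for $g$.
\end{proof}

\end{document}
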